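\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Sa}{\mathcal S}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Crit}{Crit}
\newtheorem{ttt}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{A TOPOLOGICAL CONVERSE OF THE MORSE--SARD THEOREM}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Morse--Sard theorem restricts the topology of a sufficiently differentiable mapping. We prove two converse statements.

First, every proper $C^n$ mapping of an $n$-manifold into a manifold of any dimension becomes $C^\infty$ after homeomorphic changes of variables in the source and the target. The exponent $n$, which is that of Morse's theorem, is sharp: no two of the classes $C^s$, $0<s\le n$, contain the same topological types. We also determine the Sobolev classes $W^k_p$ with this smoothing property.

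Second, a continuous mapping of a closed $n$-manifold into $\R^m$ is topologically equivalent to a smooth one if and only if it satisfies, in suitable coordinates, a topological form of Sard's theorem. This characterization holds when $n\le3$ or $n\ge m+5$, and it fails for every other pair of dimensions.
\end{abstract}

\section{Introduction}

By the theorem of Morse \cite{Mo} and Sard \cite{Sa}, the critical values of a $C^k$ mapping $v\colon\R^n\to\R^m$ form a null set as soon as $k\ge\max(n-m+1,1)$. For real functions this requires $n$ derivatives, and Whitney \cite{Wh} showed that fewer do not suffice. More precise information is available for the sets
$$Z_{v,j}=\{x:\rank\nabla v(x)<j\},\qquad 1\le j\le\min(n,m).$$

\noindent{\bf Theorem A (Dubovitski\u{\i} \cite{Du}, Federer \cite[3.4.3]{Fed}).}
{\sl If $v\in C^k(\R^n,\R^m)$, then}
\begin{equation}\label{DF}
\Ha^q\bigl(v(Z_{v,j})\bigr)=0,\qquad q=j-1+\frac{n-j+1}{k}.
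\end{equation}

The weakest assumptions under which such conclusions survive were studied by Bourgain, Korobkov and Kristensen \cite{BKK,KK}. Haj\l{}asz, Korobkov and Kristensen \cite{HKK} then united the known statements in a single bridge theorem for Sobolev--Lorentz mappings. We need the following case of these results.

\medskip
\noindent{\bf Theorem B (\cite{BKK,KK}, see \cite[Theorem 4.2]{HKK}).}
{\sl If $v\in C^1\cap W^n_{1,\rm loc}(\R^n,\R^m)$, then \eqref{DF} holds with $k=n$.}\footnote{In these papers $v$ need not be $C^1$, and an $\Ha^1$-null set is removed from $Z_{v,j}$. For $v\in C^1$ the image of that set is $\Ha^1$-null, and so it is negligible because $q\ge1$.}
\medskip

Part of the content of these theorems is topological. For example, a $C^n$ function on a closed $n$-manifold is a fibre bundle over a dense open set of values, and this property survives homeomorphic changes of variables. Call $f,F\colon M\to N$ {\bf topologically equivalent} if
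$$F=h\circ f\circ g$$
for some homeomorphisms $g$ of $M$ and $h$ of $N$. Call $f$ {\bf topologically smooth} if it is topologically equivalent to a $C^\infty$ mapping. Throughout, $M$ and $N$ are smooth manifolds without boundary, of dimensions $n\ge1$ and $m\ge1$.

Do the derivatives beyond those required by Morse and Sard impose any further restriction on the topology of a mapping? One might expect so. The exponent in \eqref{DF} keeps improving with $k$. Moreover, Harrison \cite{Har} found, for every finite $k$, $C^k$ diffeomorphisms of surfaces that are not topologically conjugate to any $C^{k+1}$ diffeomorphism. Nevertheless, the answer is no.

\begin{ttt}\label{T1}
Let $f\colon M\to N$ be a proper mapping of class $C^n$ or, more generally, of class $C^1\cap W^n_{1,\rm loc}$. Then there are a $C^1$ diffeomorphism $g$ of $M$ and a homeomorphism $h$ of $N$ of class $C^\infty$ such that
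$$h\circ f\circ g\in C^\infty(M,N).$$
Given complete Riemannian metrics, $g$ and $h$ can be chosen arbitrarily uniformly close to the identity.
\end{ttt}

No assumption is made on the singularities of $f$ or on the dimension of $N$. Below the threshold $n$, on the other hand, every H\"older exponent is topologically visible.

\begin{ttt}\label{T2}
Let $M$ be closed and $0<s<t\le\infty$. Every $C^s$ mapping $M\to N$ is topologically equivalent to a $C^t$ mapping if and only if $s\ge n$.
\end{ttt}

\begin{cor}\label{Sob}
Let $M$ be closed, $k\in\mathbb N$ and $1\le p<\infty$. Every continuous mapping $M\to N$ of class $W^k_p$ is topologically smooth if and only if $k>n$, or $k=n$ and $(n-1)p>n$.
\end{cor}

The closest earlier results known to us concern changes of variable in the source alone. For functions of one variable, Bruckner and Goffman \cite{BG} and Laczkovich and Preiss \cite{LP} determined when such a change produces a function of class $C^1$ or $C^k$. In higher dimensions, Ohmoto and Shiota \cite{OS} and Paw\l{}ucki \cite{Pa} made continuous semialgebraic mappings $C^1$ and $C^k$, respectively, by means of triangulations. The mappings considered here need not be triangulable.

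We close the introduction with two remarks.

\begin{rem}
By Theorem \ref{T1}, a proper $C^n$ mapping is a locally uniform limit of smooth mappings of the same topological type. The maximal rank of these approximations does not exceed that of $f$.
\end{rem}

\begin{rem}
If $f$ is not proper, the proof of Theorem \ref{T1} still makes $h\circ f\circ g$ smooth near any prescribed compact subset of $M$.
\end{rem}

\section{A converse of the Morse--Sard theorem for continuous mappings}

We now drop all differentiability assumptions and ask which continuous mappings are topologically smooth. Let $M$ be closed and let $p\colon M\to\R^j$ be continuous. A point of $M$ is {\bf topologically regular} for $p$ if it has a neighbourhood that admits a homeomorphism onto an open subset of $\R^n$ whose first $j$ coordinates are $p$. For $j>n$ there are no such points. Denote by $\Delta(p)$ the image of the set of all other points. It is compact. If $p\in C^1$, it is contained in the usual set of critical values.

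For $y\in\R^m$ write $y^j=(y_1,\dots,y_j)$, and similarly $f^j=(f_1,\dots,f_j)$. A compact subset of $\R^j$ is {\bf thin} if it contains no nondegenerate segment parallel to the last coordinate axis. For $j=1$ this means that it is nowhere dense.

We say that $f\colon M\to\R^m$ has the {\bf topological Sard property} if there is a homeomorphism $\Psi$ of $\R^m$ such that
\begin{equation}\label{TS}
\Delta\bigl((\Psi\circ f)^j\bigr)\ \text{ is thin for }\ j=1,\dots,m.
\end{equation}
In other words, for every choice of the values of the first $j-1$ coordinates, a dense set of values of the $j$-th coordinate gives a topologically regular value. This property is invariant under topological equivalence.

\begin{ttt}\label{T3}
Let $M$ be closed, and let $n\le3$ or $n\ge m+5$. A continuous mapping $f\colon M\to\R^m$ is topologically smooth if and only if it has the topological Sard property.
\end{ttt}

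\begin{cor}
A continuous real function $f$ on a closed smooth manifold of dimension $n\ne4,5$ is topologically smooth if and only if $\Delta(f)$ is nowhere dense.
\end{cor}

The condition is necessary in all dimensions. For sufficiency, the range of dimensions in Theorem \ref{T3} is exact.

\begin{ttt}\label{T4}
Let $4\le n\le m+4$. There are a closed smooth $n$-manifold $M$ and a continuous mapping $f\colon M\to\R^m$ with the topological Sard property that is not topologically smooth for any smooth structure on $M$.
\end{ttt}

The proofs of Theorems \ref{T1} and \ref{T3} follow one plan. We choose coordinates in the target in which the critical values of every $f^j$ are thin. We then change variables in the source so that each $f^j$ becomes smooth over the complement of a thin set. Lastly, we flatten the target along these sets, one coordinate at a time.

Absorbing a singularity by a flat homeomorphism is a classical device. Proceeding one coordinate at a time after choosing good directions is modelled on cylindrical decomposition in semialgebraic geometry. Here the good directions come from the fact that, for $k=n$ and $j\ge2$, the exponent in \eqref{DF} is strictly less than $j$. For continuous mappings, the change of variables in the source rests on the results recalled in Section \ref{top}. We apply them on disjoint small boxes at staggered heights, so that no parametrized smoothing theory is needed.

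\section{Preliminaries}

Smooth means $C^\infty$, and the inverse of a smooth homeomorphism need not be smooth. For noninteger $s$, $C^s$ is the local H\"older class. Sobolev classes of continuous mappings between manifolds are defined in charts. They are preserved by composition with smooth mappings, by the chain rule and the Gagliardo--Nirenberg inequalities. Theorems A and B are local and hence apply on manifolds. A {\bf box} is a product of bounded open intervals, and $\R^0$ is a point. ``Near a set'' means ``in some neighbourhood of it''.

The first lemma is the familiar stability of submersions.

\begin{lem}\label{stab}
Let $U\subset\R^n$ be open, $u\colon U\to\R^j$ a $C^1$ submersion, and $K\subset U$ compact. If $\varphi\in C^1(\R^n,\R^j)$ is supported in $K$ and $\|\varphi\|_{C^1}$ is small, there is a $C^1$ diffeomorphism $g$ of $\R^n$, equal to the identity outside $K$, with $u\circ g=u+\varphi$. Moreover, $\|g-\id\|_{C^1}\to0$ as $\|\varphi\|_{C^1}\to0$.
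\end{lem}

\begin{proof}
Choose a smooth field $V$ of $n\times j$ matrices such that $\nabla u\cdot V$ is invertible on $K$. The mapping
$$(x,\sigma)\mapsto\bigl(x,\ u(x+V(x)\sigma)-u(x)\bigr)$$
fixes the points $(x,0)$ and is a $C^1$ diffeomorphism between neighbourhoods of $K\times\{0\}$. Write its inverse as $(x,z)\mapsto(x,\sigma(x,z))$. Put $g(x)=x+V(x)\sigma(x,\varphi(x))$ near $K$, and $g(x)=x$ elsewhere. Since $\sigma(x,0)=0$ and $\nabla_x\sigma(x,0)=0$, the mapping $g$ tends to the identity in $C^1$ as $\varphi\to0$ in $C^1$. In particular it is a diffeomorphism for small $\varphi$.
\end{proof}

An {\bf $\e$-bump} of a real function $u$ is an open set $D$ with nonempty boundary such that $u$ equals a constant $c$ on $\partial D$ and $|u-c|\ge\e$ somewhere in $D$. The next estimate is obtained by the polynomial approximation method of Vitushkin and Yomdin, cf.\ \cite{Yo}.

\begin{lem}\label{bump}
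Let $M$ be closed, $0<t<\infty$ and $u\in C^t(M,\R)$. A family of pairwise disjoint $\e$-bumps of $u$ has at most $C\e^{-n/t}$ members, where $C$ does not depend on $\e$.
\end{lem}

\begin{proof}
We may assume that $\e$ is at most the oscillation of $u$. By Taylor's formula, $M$ is covered by at most $C\e^{-n/t}$ closed coordinate cubes $Q$, on each of which $|u-P|<\e/4$ for a polynomial $P$ of degree at most $\max(t,1)$. After adding a small generic linear function, $P$ has only nondegenerate critical points on each open face of $Q$, including the interior. By B\'ezout's theorem the number of these points, together with the vertices, is at most $C(n,t)$.

Let $D$ be an $\e$-bump, and suppose for instance that $u\ge c+\e$ at a point of $D\cap Q$. The maximum of $P$ on $\overline D\cap Q$ is not attained on $\partial D$. Hence $D$ contains a local maximum of $P|_Q$, which is one of the points just counted.
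\end{proof}

\section{Submersions and smooth structures on topological manifolds}\label{top}

Here we recall three theorems that are used only for Theorem \ref{T3}. The first is a relative topological form of Ehresmann's theorem. It follows from Siebenmann's union lemma for product charts and the compactness of $M$.

\begin{ttt}[{\cite[\S6]{Si}}]\label{triv}
Let $M$ be closed, $p\colon M\to\R^j$ continuous, $y\notin\Delta(p)$ and $X=p^{-1}(y)$. Let $A\subset X$ be compact. Let $\beta_0$ be an open embedding into $M$ of a neighbourhood of $A\times\{y\}$ in $X\times\R^j$, with $p(\beta_0(x,y'))=y'$ and $\beta_0(x,y)=x$. Then there are a neighbourhood $O$ of $y$ and a homeomorphism $\beta\colon X\times O\to p^{-1}(O)$ that satisfies the same two identities and equals $\beta_0$ near $A\times\{y\}$.
\end{ttt}

The second is the Edwards--Kirby deformation theorem, in its isotopy extension form.

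\begin{ttt}[{\cite[Theorem 5.1]{EK}}]\label{ext}
Let $T$ be a topological manifold without boundary, $Y\subset T$ open, $Y_0\subset Y$ compact, and $V$ a neighbourhood of a closed set $D\subset T$. Give the compact-open topology to the space of embeddings $\kappa\colon Y\to T$ that equal the identity on $V\cap Y$.

There are a compact set $Y_1\subset Y$ and, for all $\kappa$ near the inclusion, homeomorphisms $e_\tau(\kappa)$ of $T$, $0\le\tau\le1$, with the following properties. They depend continuously on $(\kappa,\tau)$ and equal the identity on $D$ and outside $Y_1$. Furthermore, $e_0(\kappa)=\id$, $e_1(\kappa)=\kappa$ on $Y_0$, and $e_\tau(\kappa)=\id$ when $\kappa$ is the inclusion.
\end{ttt}

\begin{ttt}\label{prod}
Let $X$ be a closed topological manifold, $Q\subset\R^r$ a box, $r\ge1$, and $\Sigma$ a smooth structure on $X\times Q$. Let $A\subset X$ be compact. Suppose that, for some open $A'\supset A$, the structure $\Sigma$ on $A'\times Q$ is the product of a smooth structure on $A'$ and the standard one on $Q$. Assume that $\dim X\ge5$ or $\dim X+r\le3$.

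Then there are a smooth structure $\Theta$ on $X$ and a diffeomorphism
$$\phi\colon(X\times Q,\Sigma)\to(X,\Theta)\times Q$$
that equals the identity on $A\times Q$ and is arbitrarily uniformly close to the identity.
\end{ttt}

For $\dim X\ge5$ this combines the product structure theorem with the theorem that concordance implies small isotopy \cite[Essay I, Theorems 5.1 and 4.1]{KS}. In dimensions at most three it is the relative form of the existence and uniqueness of smooth structures \cite{Moi,Mu,Ham}.

\section{Proofs of the main results}

\subsection{Flattening the target along thin sets}

\begin{lem}\label{flat1}
Let $d\ge0$, let $\Delta\subset\R^d\times(-R,R)$ be thin, and let $\Omega$ be a smooth manifold. Let $F\colon\Omega\to\R^d$ be smooth. Let $u\colon\Omega\to\R$ be continuous, and smooth on the open set where $(F,u)\notin\Delta$. Then for each $\e>0$ there is a smooth function $\eta(w,t)$ on $\R^d\times\R$, strictly increasing in $t$, such that $\eta(F,u)\in C^\infty(\Omega)$ and
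\begin{equation}\label{eta}
|\eta(w,t)-t|\le\e,\qquad\eta(w,t)=t\ \text{ for }|t|\ge R.
\end{equation}
\end{lem}

\begin{proof}
Call a smooth function $\eta$ admissible if it satisfies \eqref{eta}, $\partial_t\eta\ge0$, and $\partial_t\eta=0$ near $\Delta$. For such $\eta$ the function $\eta(F,u)$ is smooth. This is clear at points where $(F,u)\notin\Delta$. Near any other point $x_0$ it equals $\eta(F(x),u(x_0))$.

We claim that for each $(w_0,t_0)\notin\Delta$ some admissible $\eta$ has $\partial_t\eta(w_0,t_0)>0$. Divide $[-R,R]$ into intervals of length at most $\e$. Each section $\Delta_w=\{t:(w,t)\in\Delta\}$ is compact and nowhere dense. Hence there is a smooth $\rho_w\ge0$ on $\R$ that vanishes near $\Delta_w$, equals $1$ for $|t|\ge R$, and has mean value $1$ on each interval of the division. We can also arrange that $\rho_{w_0}(t_0)>0$. The primitive $\theta_w$ of $\rho_w$ with $\theta_w(-R)=-R$ satisfies \eqref{eta}.

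Since $\Delta$ is compact, $w$ has a neighbourhood $U_w$ such that $U_w\times\supp\rho_w$ misses $\Delta$. Take a locally finite smooth partition of unity $\{\chi_\alpha\}$ with $\supp\chi_\alpha\subset U_{w_\alpha}$, such that $w_\alpha=w_0$ and $\chi_\alpha(w_0)>0$ for some $\alpha$. The function $\sum_\alpha\chi_\alpha(w)\theta_{w_\alpha}(t)$ proves the claim.

Now choose admissible functions $\eta_0,\eta_1,\dots$ such that the sets $\{\partial_t\eta_\nu>0\}$, $\nu\ge1$, cover the complement of $\Delta$. Put
$$\eta=\eta_0+\sum_{\nu\ge1}c_\nu(\eta_\nu-\eta_0),\qquad c_\nu>0,\quad\sum_\nu c_\nu\le1.$$
If the $c_\nu$ decrease fast enough, this series converges in the Fr\'echet space $C^\infty(\R^{d+1})$, and its composition with $(F,u)$ converges in $C^\infty(\Omega)$. As a convex combination of the $\eta_\nu$, the function $\eta$ satisfies \eqref{eta} and $\partial_t\eta\ge0$, with strict inequality off $\Delta$. Since $\Delta$ is thin, $\eta$ is strictly increasing in $t$.
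\end{proof}

\begin{lem}\label{flat}
Let $\Omega$ be a smooth manifold and $f\colon\Omega\to(-R,R)^m$ continuous. Suppose that for each $j$ there is a thin set $\Delta_j\subset(-R,R)^j$ such that $f_j$ is smooth on $\{f^j\notin\Delta_j\}$. Then there is a smooth homeomorphism $h$ of $\R^m$ such that $h\circ f$ is smooth. It can be chosen equal to the identity outside $[-R-1,R+1]^m$ and arbitrarily uniformly close to the identity.
\end{lem}

\begin{proof}
We make the components smooth one after another. Suppose that $f^{j-1}$ is already smooth. Let $\eta$ be given by Lemma \ref{flat1} for $F=f^{j-1}$, $u=f_j$ and $\Delta=\Delta_j$. Take a smooth $\chi\colon\R^{m-1}\to[0,1]$ that equals $1$ on $[-R,R]^{m-1}$ and is supported in $[-R-1,R+1]^{m-1}$. Put
$$T(y)=y+\chi(y_1,\dots,y_{j-1},y_{j+1},\dots,y_m)\bigl(\eta(y^j)-y_j\bigr)e_j.$$
This smooth mapping preserves every line parallel to $e_j$, is strictly increasing on it, and is the identity outside $[-R-1,R+1]^m$. So it is a homeomorphism.

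On $(-R,R)^m$, which it preserves, $T$ simply replaces $y_j$ by $\eta(y^j)$. Thus $(T\circ f)^j$ is smooth. For $l>j$, the induced homeomorphism of $(-R,R)^l$ is a homeomorphism of the first $l-1$ variables times the identity in $y_l$, and so it takes $\Delta_l$ to a thin set. Hence $T\circ f$ satisfies the hypotheses for all $l>j$, and we can continue.
\end{proof}

\subsection{Smoothing of differentiable mappings}

For a $C^1$ mapping $p$ into $\R^j$ and a compact set $K$, put
$$\Crit(p,K)=p\bigl(\{x\in K:\rank\nabla p(x)<j\}\bigr).$$
This set is compact. Denote by $\Sa$ the class of $C^1$ mappings $f\colon M\to N$ with the following property: for every compact $K\subset M$ and every smooth $\pi\colon N\to\R^j$, the set $\Crit(\pi\circ f,K)$ is null if $j=1$, and has Hausdorff dimension less than $j$ if $j\ge2$.

We have
\begin{equation}\label{incl}
C^1\cap W^n_{1,\rm loc}\subset\Sa.
\end{equation}
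For $j\le n$ this is Theorem B, in which $q=j-(j-1)/n$. For $j>n$ the whole image has dimension at most $n$. Also, directly from the definition,
\begin{equation}\label{inv}
f\in\Sa,\quad h\ \text{smooth},\quad g\ \text{a $C^1$ diffeomorphism}\quad\Longrightarrow\quad h\circ f\circ g\in\Sa.
\end{equation}
We shall prove Theorem \ref{T1} for every proper $f\in\Sa$.

\begin{lem}\label{coord}
Let $f\in\Sa$ and let $K\subset M$ be compact. Suppose that $f(K)$ lies in an open set $V\subset N$ diffeomorphic to $\R^m$. Then there is a smooth diffeomorphism $\Psi\colon V\to\R^m$ such that all the sets $\Delta_j=\Crit((\Psi\circ f)^j,K)$ are thin.
\end{lem}

\begin{proof}
A smooth mapping $V\to\R^j$ agrees near $f(K)$ with one defined on $N$. So the definition of $\Sa$ applies in any smooth coordinates on $V$.

Start with arbitrary coordinates and treat $j=m,\dots,2$ in this order. The current set $\Delta_j\subset\R^{j-1}\times\R$ has dimension less than $j$. Let $\gamma$ be the polynomial curve given for it by Theorem \ref{dir} of the Appendix. Compose the coordinates with the shear
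$$(w,t,y')\mapsto(w-\gamma(t),t,y'),\qquad(w,t,y')\in\R^{j-1}\times\R\times\R^{m-j}.$$
This makes $\Delta_j$ thin. For $l>j$ the shear acts on $\R^l$ as a diffeomorphism of $\R^{l-1}$ times the identity, so $\Delta_l$ stays thin. In the final coordinates $\Delta_1$ is null, and hence thin.
\end{proof}

\begin{lem}\label{source}
Let $\Omega\subset\R^n$ be bounded and open. Let $f$ be a $C^1$ mapping of a neighbourhood of $\overline\Omega$ into $\R^m$ that is smooth near a compact set $L\subset\overline\Omega$. Then there is a $C^1$ diffeomorphism $g$ of $\R^n$ such that each $(f\circ g)^j$ is smooth on the subset of $\Omega$ where it has rank $j$. It can be chosen equal to the identity outside $\Omega$ and near $L$, and arbitrarily $C^1$-close to the identity.
\end{lem}

\begin{proof}
Suppose that $f^1,\dots,f^{j-1}$ already have the required property. It suffices to achieve it for $f^j$ by a diffeomorphism of the stated kind that preserves $f^{j-1}$.

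Let $U=\{x\in\Omega:\rank\nabla f^j(x)=j\}$, and note that $f^{j-1}$ is smooth on $U$. Let $W\supset L$ be an open set on which $f$ is smooth, and let $L'\subset W$ be a compact neighbourhood of $L$. Choose $\zeta_\nu\in C_c^\infty(U\setminus L')$, $\nu\ge1$, with supports locally finite in $U$, such that the interiors of the sets $\{\zeta_\nu=1\}$ cover $U\setminus W$.

Put $G_0=\id$ and $a_0=f_j$. Suppose that $G_{\nu-1}$ is a $C^1$ diffeomorphism with compact support in $U\setminus L'$ and that $f^j\circ G_{\nu-1}=(f^{j-1},a_{\nu-1})$. This mapping is a submersion on $U$. Take a smooth function $b$ that is $C^1$-close to $a_{\nu-1}$ near $\supp\zeta_\nu$, and set
$$a_\nu=(1-\zeta_\nu)a_{\nu-1}+\zeta_\nu b.$$
Lemma \ref{stab} gives a diffeomorphism $g_\nu$, supported in $\supp\zeta_\nu$, such that $G_\nu=G_{\nu-1}\circ g_\nu$ satisfies $f^j\circ G_\nu=(f^{j-1},a_\nu)$. Fix a small $\e>0$. Since $\nabla G_{\nu-1}$ is uniformly continuous, $b$ can be chosen so that $\|G_\nu-G_{\nu-1}\|_{C^1}<2^{-\nu}\e$.

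The limit $G$ is $\e$-close to the identity in $C^1$, and so it is a diffeomorphism. It is the identity on $L'$ and outside $U$, and it preserves $f^{j-1}$. The subset of $\Omega$ where $f^j\circ G$ has rank $j$ is $G^{-1}(U)=U$. Locally in $U$ we have $f_j\circ G=a_\nu$ for large $\nu$. Finally, $a_\nu$ is smooth wherever $a_{\nu-1}$ is, and also on the interior of $\{\zeta_\nu=1\}$. Hence $f_j\circ G$ is smooth on $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We begin with a local step. Let $f\in\Sa$ be smooth near a compact set $L$. Let $\Omega$ be open and relatively compact in a chart of $M$, with $f(\overline\Omega)\subset V\cong\R^m$. Choose coordinates in $V$ by Lemma \ref{coord} with $K=\overline\Omega$. Then take $g$ from Lemma \ref{source}, applied with $L\cap\overline\Omega$.

The thin sets $\Delta_j$ are the same for $f\circ g$ as for $f$, so $f\circ g|_\Omega$ satisfies the hypotheses of Lemma \ref{flat}. We obtain a smooth homeomorphism $h$ of $N$, compactly supported in $V$, such that $h\circ f\circ g$ is smooth on $\Omega$. This mapping is also smooth near $L$, and it belongs to $\Sa$ by \eqref{inv}. Both $g$ and $h$ are as close to the identity as we wish.

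Now let $f\in\Sa$ be proper. There are finite or countable sequences of sets $\Omega_i,V_i$ as above, both locally finite, and compact sets $K_i\subset\Omega_i$ that cover $M$. Starting from $f_{(0)}=f$, the local step gives mappings
$$f_{(i)}=h_i\circ f_{(i-1)}\circ g_i$$
that are smooth near $K_1\cup\dots\cup K_i$. We let $g_i$ and $h_i$ move points by less than $2^{-i}\e$, and by so little that $f_{(i)}(\overline\Omega_l)\subset V_l$ for all $l$. This is possible because $f_{(i)}=f_{(i-1)}$ outside a compact set, so that only finitely many $l$ are affected.

By completeness and local finiteness, the mappings $g_1\circ\dots\circ g_i$ and $h_i\circ\dots\circ h_1$, as well as their inverses, are eventually independent of $i$ on each compact set. Their limits $g$ and $h$ have the required properties.
\end{proof}

\subsection{Sharpness of the smoothness assumptions}

In this subsection $\gamma\colon[0,1]\to N$ parametrizes a straight segment in a chart.

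\begin{proof}[Proof of Theorem \ref{T2}]
For $s\ge n$ apply Theorem \ref{T1}. Let $s<n$. Decreasing $t$, we may assume that $s<t<n$. We use a self-similar function of Whitney's type, with bumps added at all scales.

Fix $r\in(s,t)$. For a large integer $l$ put
$$a=\lceil l^r\rceil,\qquad c=\lfloor(l^n-1)/a\rfloor,\qquad\rho=1/(2l).$$
If $l$ is large enough, then
\begin{equation}\label{par}
\rho^{-s}<a<(ac)^{t/n}.
\end{equation}
In the interior of the unit cube choose $ac+1$ disjoint closed cubes of side $\rho$. Call one of them $B$ and the others children. Label the children by $d\in\{0,\dots,a-1\}$, using each label $c$ times. Take $\varphi\in C_c^\infty((0,1)^n)$ with $0\le\varphi\le1$, such that $\varphi=d/a$ on every child labelled $d$, $\varphi=0$ on $\partial B$, and $\varphi=1$ somewhere in $B$.

Repeat the pattern in each child, and so on. For a cube $Q$ of generation $k\ge0$, let $\varphi_Q$ and $B_Q$ be the copies of $\varphi$ and $B$ in $Q$. Put
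$$u=\sum_{k\ge0}a^{-k}\sum_{Q\text{ of generation }k}\varphi_Q.$$
The $k$-th term has $C^s$ norm at most $C(\rho^{-s}/a)^k$, so $u\in C^s$. Also $0\le u\le1$. If $Q$ has generation $k$, then
$$u=a^{-k}(i+\varphi_Q)\quad\text{on }B_Q$$
for some $i\in\{0,\dots,a^k-1\}$, and each $i$ occurs for exactly $c^k$ cubes $Q$. Transfer $u$ to $M$ by a chart, extend it by zero, and set $f=\gamma\circ u$.

Suppose that $h\circ f\circ g\in C^t$. Choose a smooth $\pi\colon N\to\R$ such that $\theta=\pi\circ h\circ\gamma$ satisfies $\theta(1)-\theta(0)=1$. Then $\theta\circ u\circ g\in C^t$, and the $a^k$ numbers
$$\e_i=\bigl|\theta((i+1)a^{-k})-\theta(ia^{-k})\bigr|$$
have sum at least $1$. The sets $g^{-1}(\Int B_Q)$ of generation $k$ are pairwise disjoint, and the $c^k$ of them that correspond to $i$ are $\e_i$-bumps of $\theta\circ u\circ g$. By Lemma \ref{bump}, the $\nu$-th largest of the $\e_i$ is at most $C(\nu c^k)^{-t/n}$. Summing over $\nu\le a^k$ gives
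$$1\le C\bigl(a\,(ac)^{-t/n}\bigr)^k,$$
which contradicts \eqref{par} for large $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Sob}]
In the stated cases $W^k_p\subset C^1\cap W^n_1$, and Theorem \ref{T1} applies. If $k<n$, use Theorem \ref{T2} with $s=k$. There remains the case $k=n$, $(n-1)p\le n$.

Let $u$ be smooth near $0\in\R^n$. Let $\zeta$ be a smooth function with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. For small $\delta$ put
$$\varphi_\delta(x)=\zeta\Bigl(\frac{\log|x|}{\log\delta}\Bigr)\bigl(u(x)-u(0)\bigr).$$
This function is smooth and supported in $\{|x|\le\delta\}$. It satisfies $|\varphi_\delta|\le C\delta$ and
$$|\nabla^n\varphi_\delta|\le C+\frac{C|x|^{1-n}}{|\log\delta|}\,1_{\{|x|\ge\delta^2\}}.$$
Thus $\varphi_\delta\to0$ uniformly and in $W^n_p$, while $u-\varphi_\delta$ is constant near $0$.

Start with a smooth function $M\to(0,1)$ that is not locally constant, and run through a countable base of open sets. Whenever one of them misses the finitely many closed balls chosen so far, use such a perturbation inside it to make the function constant on a new ball. With sufficiently small perturbations, the limit $u\colon M\to[0,1]$ is continuous, belongs to $W^n_p$, and is locally constant on a dense open set but not on $M$. The last property passes to every mapping topologically equivalent to $\gamma\circ u$, and no $C^1$ mapping has it.
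\end{proof}

\subsection{Smoothing of continuous mappings}

The necessity in Theorem \ref{T3} follows from \eqref{incl} and Lemma \ref{coord}, with $K=M$ and $V=N=\R^m$.

For sufficiency, we assume throughout this subsection that $M$ is closed, that $n\le3$ or $n\ge m+5$, and that \eqref{TS} holds with $\Psi=\id$. The sets $\Delta(f^j)$ do not change when $f$ is composed with a homeomorphism of $M$.

A system of compact sets $C_l\subset\R^l$, $l=1,\dots,m$, is {\bf adapted} to $f$ if each $f^l$ is a smooth submersion near $(f^l)^{-1}(C_l)$. The following lemma is the heart of the proof.

\begin{lem}\label{step}
Let $(C_l)$ be adapted to $f$. Given $j$, a nonempty open interval $I$ and $\e>0$, there are a homeomorphism $g$ of $M$, $\e$-close to the identity, and a compact set $C_j'\supset C_j$ such that
\begin{itemize}
\item[\rm(i)] the system with $C_j$ replaced by $C_j'$ is adapted to $f\circ g$;
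\item[\rm(ii)] $(f^l\circ g)^{-1}(y)=(f^l)^{-1}(y)$ for all $l$ and all $y\in C_l$;
\item[\rm(iii)] $\{w\}\times I$ meets $\Int C_j'$ for every $w\in f^{j-1}(M)$.
\end{itemize}
\end{lem}

\begin{proof}
{\bf Step 1. Reduction.}
Call $w\in\R^{j-1}$ settled if $\{w\}\times I$ meets $\Int C_j$. This is an open condition. Put $C_0=\R^0$. For $i=j-1,\dots,0$ in turn, we shall compose $f$ with an arbitrarily small homeomorphism and enlarge $C_j$, respecting (i) and (ii), so as to settle all $w\in f^{j-1}(M)$ with $w^i\in C_i$. The round $i=0$ then gives (iii).

Fix $i$, and let $f$ and $C_j$ denote the result of the preceding rounds. Let $P$ be the compact set of unsettled $w\in f^{j-1}(M)$ with $w^i\in C_i$. By the preceding rounds,
\begin{equation}\label{avoid}
w^l\notin C_l\qquad\text{for }w\in P,\quad i<l<j.
\end{equation}
Put
$$p=f^j,\qquad S=\bigcup_{l\ge j}(f^l)^{-1}(C_l).$$
Then $p$ is a smooth submersion near the compact set $S$.

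Let $O$ be the set of $y\in\R^j\setminus\Delta(p)$ such that $y^l\notin C_l$ for $i<l<j$, and $f^i$ is a smooth submersion near $(f^i)^{-1}(y^i)$. This set is open. Since $\Delta(p)$ is thin, \eqref{avoid} shows that for every $w\in P$ we have $(w,t)\in O$ for a dense set of $t$. We write points of $\R^j$ as $(b,z)\in\R^i\times\R^{j-i}$.

\smallskip
{\bf Step 2. Good boxes.}
Call a box $B\times Q\subset O$ good if there are a closed topological $(n-j)$-manifold $X$, possibly empty, a compact set $A\subset X$, an open set $A'\supset A$ with a smooth structure, and a homeomorphism
$$\beta\colon X\times B\times Q\to p^{-1}(B\times Q),\qquad p(\beta(x,b,z))=(b,z),$$
such that $\beta$ is a diffeomorphism of $A'\times B\times Q$ onto its image and
\begin{equation}\label{SA}
S\cap p^{-1}(B\times Q)\subset\beta(\Int A\times B\times Q).
\end{equation}
A box contained in a good box is good.

Every $y\in O$ lies in a good box. Indeed, let $X=p^{-1}(y)$. Take a compact neighbourhood $A$ of $X\cap S$ in $X$ near which $p$ is a smooth submersion. Flows of smooth vector fields lifting the coordinate fields give a smooth product chart $\beta_0$ near $A\times\{y\}$. Theorem \ref{triv} then provides $\beta$. By compactness of $S$, \eqref{SA} holds on all sufficiently small boxes around $y$.

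\smallskip
{\bf Step 3. Smoothing over one box.}
Let $B\times Q$ be good, $b_0\in B$, $Z\subset Q$ compact and $\delta>0$. We claim that $b_0$ has a neighbourhood $B_0\subset B$ with the following property.

\begin{itemize}
\item[$(*)$] For every open $B'\subset B_0$ and every compact $D\subset B'$ there is a homeomorphism $g$ of $M$, $\delta$-close to the identity and compactly supported in $p^{-1}(B'\times Q)\setminus S$, such that $f^i\circ g=f^i$ and $p\circ g$ is a smooth submersion near $(p\circ g)^{-1}(D\times Z)$.
\end{itemize}

We may assume that $X\ne\emptyset$. Identify $X\times B\times Q$ with an open subset of $M$ by $\beta$. In the smooth structure inherited from $M$, the projection $f^i$ onto $B$ is a smooth submersion. Thus its slice $T=X\times Q$ over $b_0$ carries a smooth structure, which is a product on $A'\times Q$.

Fix a compact neighbourhood $A_1\subset A'$ of $A$. Fix a box $Q_1\Subset Q$ and a compact set $Z_1\subset Q_1$ with $Z\subset\Int Z_1$. Put $Y=X\times Q_1$ and $Y_0=X\times Z_1$.

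Either $\dim X=n-j\ge5$, or $\dim T=n-i\le3$. So Theorem \ref{prod} gives a homeomorphism $\phi$ of $T$, arbitrarily close to the identity and equal to it on $A_1\times Q$, such that $\mathrm{pr}_Q\circ\phi$ is a smooth submersion.

Next we compare nearby slices with $T$. By a partition of unity, choose smooth vector fields $V_1,\dots,V_i$ on $X\times B\times Q$ that project to the coordinate fields of $B$ and equal $\partial/\partial b_1,\dots,\partial/\partial b_i$ on $A_1\times B\times Q$. For $b$ near $b_0$ and $(x,z)\in Y$, follow the flow of $\sum_\nu(b_0-b)_\nu V_\nu$ from $(x,b,z)$ for unit time. The endpoint $r_b(x,z)$ lies in $T$.

The mappings $r_b\colon Y\to T$ are embeddings that depend continuously on $b$ and equal the identity on $A_1\times Q_1$, and $r_{b_0}$ is the inclusion. Moreover, $(x,b,z)\mapsto(b,r_b(x,z))$ is a local diffeomorphism into $B\times T$. Hence, with $\kappa_b=\phi\circ r_b$,
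\begin{equation}\label{sub}
(x,b,z)\mapsto\bigl(b,\ \mathrm{pr}_Q\,\kappa_b(x,z)\bigr)\quad\text{is a smooth submersion.}
\end{equation}

Apply Theorem \ref{ext} to $Y_0\subset Y\subset T$, the closed set $A\times Q$ and its neighbourhood $A_1\times Q$. Choose first $\phi$ close to the identity, and then $B_0\Subset B$ small. The homeomorphisms $e_\tau(\kappa_b)$, $b\in B_0$, are then defined and as close to the identity as we wish. In particular, we may assume that $e_1(\kappa_b)^{-1}(X\times Z)\subset\Int Y_0$.

Given $B'$ and $D$, take a continuous $\lambda\colon B'\to[0,1]$ with compact support that equals $1$ near $D$. Let $g$ act on the slice over $b\in B'$ by $e_{\lambda(b)}(\kappa_b)$, and as the identity elsewhere. Its support misses $S$ by \eqref{SA}. Near $(p\circ g)^{-1}(D\times Z)$, the mapping $p\circ g$ is the one in \eqref{sub}. This proves $(*)$.

\smallskip
{\bf Step 4. Choice of disjoint boxes.}
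Fix disjoint nonempty open intervals $I_0,\dots,I_i\subset I$. Let $P'$ be the projection of $P$ to $\R^i$, and put $P_b=\{z'\in\R^{j-1-i}:(b,z')\in P\}$.

Fix $b_0\in P'$ and $a\in\{0,\dots,i\}$. By Steps 1 and 2, for each $z'\in P_{b_0}$ there is a good box $B\times Q'\times J$ with $b_0\in B$, $z'\in Q'$ and $J\subset I_a$. Select finitely many of these boxes, and compact sets $Z'\subset Q'$ whose interiors cover $P_{b_0}$. The same interiors cover $P_b$ for all $b$ near $b_0$. Shrink the intervals $J$ so that they are pairwise disjoint, and choose nondegenerate compact intervals $J'\subset J$.

We obtain a finite family $\mathcal F(b_0,a)$ of pairs $(Q,Z)=(Q'\times J,\ Z'\times J')$, in which the boxes $Q$ are pairwise disjoint. Choose a neighbourhood $B(b_0)$ of $b_0$ on which, for every $a$, the above covering property of $P_b$ holds and $(*)$ holds for all pairs in $\mathcal F(b_0,a)$.

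Since $P'\subset\R^i$ is compact, its cover by the sets $B(b_0)$ has a finite open refinement $\{B_\alpha\}$ that splits into $i+1$ families of pairwise disjoint sets. Let $a_\alpha\in\{0,\dots,i\}$ be the number of the family containing $B_\alpha$, and let $B_\alpha\subset B(b_\alpha)$. Choose compact sets $D_\alpha\subset B_\alpha$ whose interiors cover $P'$. The sets
$$B_\alpha\times Q,\qquad(Q,Z)\in\mathcal F(b_\alpha,a_\alpha),$$
are pairwise disjoint. Indeed, for the same $\alpha$ the boxes $Q$ are disjoint. For different $\alpha$ in one family the sets $B_\alpha$ are disjoint. For different families the last coordinates lie in disjoint intervals $I_a$.

Apply $(*)$ over each of these sets, with $D=D_\alpha$. The resulting homeomorphisms have disjoint supports, so they combine into a single homeomorphism $g$ that is $\delta$-close to the identity. Add all the sets $D_\alpha\times Z$ to $C_j$. Every point of $P$ is now settled, and $p\circ g$ is a smooth submersion near the preimage of the added sets.

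It remains to check that the old sets are respected. For $l\le i$ we have $f^l\circ g=f^l$. For $l>i$ the support of $g$ misses $(f^l)^{-1}(C_l)$: if $l<j$ this follows from the definition of $O$, and if $l\ge j$ that set lies in $S$. Thus (i) and (ii) hold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Start with empty sets $C_l$, and apply Lemma \ref{step} successively to all pairs $(j,I)$ in which $I$ has rational endpoints. We obtain homeomorphisms $G_\nu=g_1\circ\dots\circ g_\nu$ and increasing systems $(C_l^\nu)$ adapted to $f\circ G_\nu$. The homeomorphism group of $M$ is complete in the metric of uniform convergence of mappings and their inverses. So, if each $g_\nu$ is chosen close enough to the identity, the $G_\nu$ converge to a homeomorphism $G$.

Suppose that $f^j(G(x))\in\Int C_j^\nu$. Then $f^j(G_\mu(x))\in C_j^\nu$ for large $\mu$, and (ii) gives $f^j(G_\mu(x))=f^j(G_\nu(x))$. Hence $f^j\circ G=f^j\circ G_\nu$ on the open set $(f^j\circ G)^{-1}(\Int C_j^\nu)$, and so $f^j\circ G$ is smooth there. Therefore it is smooth outside the preimage of the compact set
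$$\Delta_j=f^j(M)\setminus\bigcup_\nu\Int C_j^\nu.$$
This set is thin by (iii). Lemma \ref{flat}, applied to $f\circ G$ with $\Omega=M$, completes the proof.
\end{proof}

\subsection{The exceptional dimensions}

We use two facts of four-dimensional topology, see \cite{FQ}.

(a) The Poincar\'e homology sphere $\Pi$ bounds a compact contractible topological $4$-manifold $W$, whose double is homeomorphic to $S^4$ (Freedman). It bounds no smooth one (Rokhlin).

(b) The closed simply connected topological $4$-manifold $E$ with intersection form $E_8\oplus E_8$ has no smooth structure (Donaldson \cite{Do}). Its Kirby--Siebenmann invariant vanishes, so $E\times S^1$ has a smooth structure.

\begin{proof}[Proof of Theorem \ref{T4}]
Put $r=\max(1,n-4)\le m$, and regard $\R^r$ as $\R^r\times\{0\}\subset\R^m$.

If $n=4$, write $M=S^4=W\cup(\Pi\times[-1,1])\cup W$. Let $f$ be the projection to $[-1,1]$ on the middle part, and let it equal $\pm1$ on the two copies of $W$. Then $\Delta(f^1)\subset\{\pm1\}$, and $\Delta(f^j)\subset[-1,1]\times\{0\}$ for $j\ge2$. So \eqref{TS} holds.

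If $n\ge5$, let $M=E\times(S^1)^r$, with a smooth structure provided by (b), and put
$$f(x,\theta)=(\cos\theta_1,\dots,\cos\theta_r).$$
This is the projection onto $(S^1)^r$ followed by a smooth mapping. The coordinates given by Lemma \ref{coord} for that smooth mapping yield \eqref{TS} for $f$.

In either case, suppose that $F=h\circ f\circ g$ is smooth for some smooth structure on $M$. Its image is the topological $r$-cell $h([-1,1]^r)$, which contains no $(r+1)$-disc. Hence $\rank\nabla F\le r$. By Theorem A, the points of rank less than $r$ have an $\Ha^r$-null image. The open cell $h((-1,1)^r)$ has topological dimension $r$, and hence positive $\Ha^r$-measure \cite[Chapter VII]{HW}. So it contains a point $y$ such that $F$ has constant rank $r$ near $F^{-1}(y)$. This fibre is then a smooth submanifold.

For $n\ge5$ the fibre is homeomorphic to $2^r$ copies of $E$, contrary to (b). For $n=4$ it is homeomorphic to $\Pi$ and cuts $M$ into two smooth contractible manifolds, contrary to (a).
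\end{proof}

\section{Appendix}

Here we prove the statement about good directions that was used in Lemma \ref{coord}.

\begin{ttt}\label{dir}
Let $d\ge1$, and let $\Delta\subset\R^d\times\R$ be a compact set of Hausdorff dimension less than $d+1$. Then there is a polynomial mapping $\gamma\colon\R\to\R^d$ such that $\Delta$ contains no arc
\begin{equation}\label{arc}
\{(w+\gamma(t),t):t\in I\}
\end{equation}
with $w\in\R^d$ and $I$ a nondegenerate interval.
\end{ttt}

\begin{proof}
Choose $\theta\in(0,1)$ with $\Ha^{d+1-\theta}(\Delta)=0$, and an integer $L$ with $L\theta>d$. We show that
$$\gamma_a(t)=a_1t+\dots+a_{L-1}t^{L-1}$$
works for almost every $a\in(\R^d)^{L-1}$. Below, $|\cdot|$ denotes outer Lebesgue measure when applied to sets, and $C$ depends only on $d$ and $L$.

Fix $k_0\ge1$. Cover $\Delta$ by dyadic cubes $Q$ of sides $\ell(Q)\le2^{-k_0}$ with $\sum\ell(Q)^{d+1-\theta}\le1$. Let $E_k$ be the union of the cubes of side $2^{-k}$, and let $E_k^*$ be the union of their concentric triples. Then $|E_k^*|\le C2^{-k\theta}$. Denote by $\mathcal B_k$ the set of $a$ for which there is a $w$ such that
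\begin{equation}\label{bad}
\bigl|\{t:(w+\gamma_a(t),t)\in E_k\}\bigr|\ge k^{-2}.
\end{equation}
Put $\delta_k=(4Lk^2)^{-1}$ and $S_k=\{t\in\R^L:|t_\mu-t_\nu|\ge\delta_k\text{ for }\mu\ne\nu\}$. Define
$$\Phi_k(a)=\int_{\R^d}\int_{S_k}\prod_{\nu=1}^L1_{E_k^*}\bigl(w+\gamma_a(t_\nu),t_\nu\bigr)\,dt\,dw.$$

Suppose that \eqref{bad} holds. Choose $t_1,\dots,t_L$ successively in the set appearing there, keeping them $\delta_k$-separated. At each choice a set of measure at least $k^{-2}/2$ is available. For such points the integrand equals $1$, and it remains $1$ when $w$ is moved by at most $2^{-k}$ in each coordinate. Hence
\begin{equation}\label{low}
\Phi_k(a)\ge2^{-kd}(2k^2)^{-L}\qquad\text{for }a\in\mathcal B_k.
\end{equation}

On the other hand, for fixed $t\in S_k$ the linear mapping $(w,a)\mapsto(w+\gamma_a(t_\nu))_{\nu=1}^L$ has Jacobian
$$\prod_{\mu<\nu}|t_\mu-t_\nu|^d\ge\delta_k^{\,dL(L-1)/2}.$$
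A change of variables and Fubini's theorem give
\begin{equation}\label{up}
\int\Phi_k(a)\,da\le Ck^C|E_k^*|^L\le Ck^C2^{-kL\theta}.
\end{equation}
From \eqref{low} and \eqref{up} we get $|\mathcal B_k|\le Ck^C2^{-k(L\theta-d)}$.

Now fix $\lambda>0$, and let $k_0$ be so large that $\sum_{k\ge k_0}k^{-2}<\lambda$. If $\Delta$ contains an arc \eqref{arc} with $\gamma=\gamma_a$ and $|I|\ge\lambda$, then $a\in\mathcal B_k$ for some $k\ge k_0$. So the set of such $a$ has measure at most
$$C\sum_{k\ge k_0}k^C2^{-k(L\theta-d)},$$
which tends to zero as $k_0\to\infty$. Taking $\lambda=1,\frac12,\frac13,\dots$ finishes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BKK} J.~Bourgain, M.~V.~Korobkov, J.~Kristensen, On the Morse--Sard property and level sets of $W^{n,1}$ Sobolev functions on $\R^n$, {\it J. Reine Angew. Math.} 700 (2015), 93--112.
\bibitem{BG} A.~M.~Bruckner, C.~Goffman, Differentiability through change of variables, {\it Proc. Amer. Math. Soc.} 61 (1976), 235--241.
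\bibitem{Do} S.~K.~Donaldson, An application of gauge theory to four-dimensional topology, {\it J. Differential Geom.} 18 (1983), 279--315.
\bibitem{Du} A.~Ya.~Dubovitski\u{\i}, On the set of degenerate points (Russian), {\it Izv. Akad. Nauk SSSR Ser. Mat.} 31 (1967), 27--36.
\bibitem{EK} R.~D.~Edwards, R.~C.~Kirby, Deformations of spaces of imbeddings, {\it Ann. of Math.} 93 (1971), 63--88.
\bibitem{Fed} H.~Federer, {\it Geometric Measure Theory}, Springer, 1969.
\bibitem{FQ} M.~H.~Freedman, F.~Quinn, {\it Topology of 4-Manifolds}, Princeton Univ. Press, 1990.
\bibitem{HKK} P.~Haj\l{}asz, M.~V.~Korobkov, J.~Kristensen, A bridge between Dubovitski\u{\i}--Federer theorems and the coarea formula, {\it J. Funct. Anal.} 272 (2017), 1265--1295; arXiv:1603.05858.
\bibitem{Ham} A.~J.~S.~Hamilton, The triangulation of 3-manifolds, {\it Quart. J. Math. Oxford} 27 (1976), 63--70.
\bibitem{Har} J.~Harrison, Unsmoothable diffeomorphisms, {\it Ann. of Math.} 102 (1975), 85--94.
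\bibitem{HW} W.~Hurewicz, H.~Wallman, {\it Dimension Theory}, Princeton Univ. Press, 1941.
\bibitem{KS} R.~C.~Kirby, L.~C.~Siebenmann, {\it Foundational Essays on Topological Manifolds, Smoothings, and Triangulations}, Princeton Univ. Press, 1977.
\bibitem{KK} M.~V.~Korobkov, J.~Kristensen, On the Morse--Sard theorem for the sharp case of Sobolev mappings, {\it Indiana Univ. Math. J.} 63 (2014), 1703--1724.
\bibitem{LP} M.~Laczkovich, D.~Preiss, $\alpha$-variation and transformation into $C^n$ functions, {\it Indiana Univ. Math. J.} 34 (1985), 405--424.
\bibitem{Moi} E.~E.~Moise, {\it Geometric Topology in Dimensions 2 and 3}, Springer, 1977.
\bibitem{Mo} A.~P.~Morse, The behavior of a function on its critical set, {\it Ann. of Math.} 40 (1939), 62--70.
\bibitem{Mu} J.~Munkres, Obstructions to the smoothing of piecewise-differentiable homeomorphisms, {\it Ann. of Math.} 72 (1960), 521--554.
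\bibitem{OS} T.~Ohmoto, M.~Shiota, $C^1$-triangulations of semialgebraic sets, {\it J. Topol.} 10 (2017), 765--775.
\bibitem{Pa} W.~Paw\l{}ucki, Strict $C^p$-triangulations -- a new approach to desingularization, {\it J. Eur. Math. Soc.} 26 (2024), 3863--3909.
\bibitem{Sa} A.~Sard, The measure of the critical values of differentiable maps, {\it Bull. Amer. Math. Soc.} 48 (1942), 883--890.
\bibitem{Si} L.~C.~Siebenmann, Deformation of homeomorphisms on stratified sets, {\it Comment. Math. Helv.} 47 (1972), 123--163.
\bibitem{Wh} H.~Whitney, A function not constant on a connected set of critical points, {\it Duke Math. J.} 1 (1935), 514--517.
\bibitem{Yo} Y.~Yomdin, The geometry of critical and near-critical values of differentiable mappings, {\it Math. Ann.} 264 (1983), 495--515.
\end{thebibliography}

\end{document}
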